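\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode,array}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\PT}{\mathcal{P}_{\mathcal T}}
\newcommand{\Pp}{\mathcal{P}_{\perp}}
\newcommand{\hX}{\widehat X}
\newcommand{\hA}{\widehat A}
\newcommand{\hB}{\widehat B}
\newcommand{\hC}{\widehat C}
\newcommand{\hZ}{\widehat Z}
\newcommand{\bZ}{\overline Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\trace}{Tr}

\title{Semi-Random Matrix Completion: \\ Optimal Sampling Rate and Nearly Linear Time \\ with Low-Rank Updates}
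\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nuclear norm minimization recovers a $\mu$-incoherent $n\times n$ matrix of rank $r$ from randomly sampled entries, and it continues to do so when an adversary inspects the sample and reveals further entries. Known nearly linear time methods do not reproduce this guarantee. They need more samples, and they either depend polynomially on the accuracy and the condition number, or require all entries to be revealed independently. We give an algorithm that tolerates a fully adaptive adversary, needs only $O(\mu rn\log n)$ random entries, and reaches relative error $\epsilon$ in time linear in the input size up to a factor $\poly(\mu,r,\log(n/\epsilon))$. The number of samples matches the information-theoretic lower bound of Cand\`es and Tao up to a constant factor. Our analysis also shows that nuclear norm minimization itself succeeds at this rate, removing a factor $\log(2\mu r)$ from the best bound known to us. The algorithm follows a recent scheme from sparse convex optimization: hard-threshold the iterate, compute a low-rank update centered at the thresholded point, and take a convex combination.
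\end{abstract}

\section{Introduction}
Matrix completion asks to recover a low-rank matrix $M\in\reals^{n\times n}$ from its entries in a set $\Omega\subseteq[n]\times[n]$. The strongest recovery guarantees \cite{CR,CT,Gross,Recht,Chen,DC} concern the convex program
\begin{align}\label{eq:nnm}
\min\{\|X\|_* ~:~ X_{ij}=M_{ij}\ \textrm{ for all }(i,j)\in\Omega\},
\end{align}
where $\|\cdot\|_*$ is the nuclear norm. Throughout, $M\neq0$ has rank at most $r$ and compact SVD $U\Sigma V^\top$. It is \emph{$\mu$-incoherent}, $\mu\geq1$, if every row of $U$ and $V$ has squared Euclidean norm at most $\mu r/n$. We write $\Omega_0\sim\mathrm{Ber}(p)$ for a set containing each entry independently with probability $p$. Cand\`es and Tao \cite{CT} proved that no method can recover all such matrices from $\Omega_0$ unless $p\gtrsim\min\{1,\mu r\log n/n\}$. Chen \cite{Chen} showed that \eqref{eq:nnm} succeeds when $p\gtrsim\mu r\log^2n/n$, and Ding and Chen \cite{DC} improved this to $p\gtrsim\mu r\log(2\mu r)\log n/n$.

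Program \eqref{eq:nnm} has a second attractive property: if $M$ is its unique solution for $\Omega_0$, then the same is true for every $\Omega\supseteq\Omega_0$. It therefore succeeds in the \emph{semi-random model}, in which an adversary sees $M$ and $\Omega_0$, reveals any additional entries, and hands over $\Omega$ without marking the random ones. Its drawback is that it is a semidefinite program in $n^2$ variables, while the input may have only about $n\log n$ entries.

Many fast methods are available for uniform sampling, for example \cite{KMO,HW,JN,KLLST23}. Their analyses use the fact that the rescaled observations are unbiased, which an adversary can destroy. Cheng and Ge \cite{CG} showed that an adversary can indeed create bad local minima for the standard nonconvex objectives. They gave a nearly linear time reweighting method, but its sample size depends polynomially on $1/\epsilon$ and on the condition number $\kappa$ of $M$. Kelner, Li, Liu, Sidford and Tian \cite{KLLST24} obtained high accuracy in nearly linear time, in the weaker model where entries are revealed independently with unknown probabilities $p_{ij}\geq p$, and with $np$ polynomial in $\mu$, $r$ and logarithmic factors. As far as we know, it has remained open whether a nearly linear time algorithm can match the guarantee of \eqref{eq:nnm} in the semi-random model.

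Our starting point is the work of Garber \cite{Garber} on smooth convex problems with sparse or low-rank solutions. His method forms the best rank-$r$ approximation $\hX_t$ of the iterate $X_t$, computes a low-rank point $H_t$ from a subproblem centered at $\hX_t$, and sets
\begin{align}\label{eq:template}
X_{t+1}\gets(1-\gamma)X_t+\gamma H_t.
\end{align}
Low-rank updates of this form appear already in \cite{AHHL}. The thresholded center makes the second-order error of a step depend only on differences of low-rank points. As a result, the regularity of the loss and the growth of the objective may be measured in \emph{different norms}, at a price depending on the rank and not on the dimension. Such mixed-norm rates were obtained earlier with restarts and dense updates \cite{JKT}.

The theorem of \cite{Garber} does not give a fast algorithm for matrix completion directly. The loss $\frac1{2p}\sum_{(i,j)\in\Omega_0}(X_{ij}-M_{ij})^2$ has curvature about $1$ along $M$, but curvature $1/p$ along the rank-one matrix $e_ie_j^\top$ for any observed $(i,j)$. Its mixed-norm condition number is thus at least of order $1/p$, which is nearly $n$ in the regime of interest. Sharpness in the Frobenius norm also deteriorates with the dimension \cite{KS}.

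We show that the scheme \eqref{eq:template} solves the problem once it is used with a different pair of norms. We measure the loss by the weight of a \emph{maximum matching} in the graph of observed residuals. This loss is $1$-Lipschitz in the nuclear norm, whatever the adversary does. We measure growth in the \emph{entrywise $\ell_1$ norm}, scaled by $1/n$, and prove that the growth constant is absolute. The resulting contraction factor depends only on $\mu$ and $r$. For an absolute constant $C_0$ and
\[
p\geq C_0\,\mu r\log n/n,
\]
our algorithm recovers $M$ to relative error $\epsilon$ from every $\Omega\supseteq\Omega_0$, with high probability, in time $(|\Omega|+n)\poly(\mu,r,\log(n/\epsilon))$.

Two further consequences are: I. Program \eqref{eq:nnm} is exact at this optimal rate, which follows from a new adaptive construction of the dual certificate, and II. under arbitrary entrywise noise of size $\sigma$, the mean absolute error of our algorithm is $O(\mu r\sigma)$. Table \ref{table:res} compares the results.

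\begin{table}[t]\renewcommand{\arraystretch}{1.5}
\centering{\footnotesize
\newcolumntype{C}[1]{>{\centering\arraybackslash}m{#1}}
\begin{tabular}{|C{9.5em}|C{6em}|C{9.5em}|C{11em}|}\hline
Method & additional entries & required $np$ & runtime\\\hline
Program \eqref{eq:nnm} \cite{DC} & adaptive & $\mu r\log(2\mu r)\log n$ & $\poly(n,\log\frac1\epsilon)$\\\hline
Cheng and Ge \cite{CG} & adaptive & $\poly(\mu,r,\kappa,\frac1\epsilon,\log n)$ & $|\Omega|\poly(\mu,r,\kappa,\frac1\epsilon,\log n)$\\\hline
Kelner et al.\ \cite{KLLST24} & independent & $\poly(\mu,r,\log\frac n\epsilon)$ & $|\Omega|\poly(\mu,r,\log\frac n\epsilon)$\\\hline
Algorithm \ref{alg:main} (Corollary \ref{cor:main}) & adaptive & $\mu r\log n$ & $|\Omega|\poly(\mu,r,\log\frac n\epsilon)$\\\hline
Lower bound \cite{CT} & none & $\mu r\log n$ & any\\\hline
\end{tabular}}
\caption{Guarantees for semi-random matrix completion, up to absolute constants.}\label{table:res}
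\end{table}

Section \ref{sec:main} gives a deterministic condition on $\Omega$, the algorithm, and its convergence analysis. Section \ref{sec:apps} verifies the condition at the optimal sampling rate and derives the main result. Section \ref{sec:limits} discusses limitations. Appendix \ref{app:solver} explains how the low-rank updates are computed.

\section{Deterministic Setup, Algorithm, and Convergence Analysis}\label{sec:main}
We write $\|\cdot\|$ and $\|\cdot\|_F$ for the spectral and Frobenius norms. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are always entrywise. A \emph{line} of a matrix is a row or a column. Let $\Pp E=(I-UU^\top)E(I-VV^\top)$ and $\PT E=E-\Pp E$, and let $\mT$ be the range of $\PT$.

View $\Omega$ as a bipartite graph between rows and columns, and define the seminorm
\[
\|E\|_\Omega:=\max\Big\{\sum_{(i,j)\in\mathfrak m}|E_{ij}|~:~\mathfrak m\subseteq\Omega\textrm{ is a matching}\Big\}.
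\]
A matrix with entries $\pm1$ on a matching and zeros elsewhere has spectral norm at most $1$. This gives the first of the following inequalities, and the other two are standard:
\begin{align}\label{eq:basic}
\|E\|_\Omega\leq\|E\|_*,\qquad\|E\|_1\leq n\|E\|_*,\qquad\|AB^\top\|_*\leq\tfrac12(\|A\|_F^2+\|B\|_F^2).
\end{align}
If $Y$ is supported on $\Omega$ and each of its lines has $\ell_1$ norm at most $a$, then integrality of the bipartite matching polytope gives
\begin{align}\label{eq:birkhoff}
|\ip YE|\leq a\|E\|_\Omega.
\end{align}

Our analysis uses only the following properties of $M$ and $\Omega$. They are preserved when $\Omega$ is enlarged, which is why the adversary plays no further role.

\begin{assumption}\label{ass:main}
There are parameters $s\geq1$ and $\beta\geq1$ such that:
\begin{enumerate}
\item[(i)] every row of $U$ and $V$ has squared norm at most $s/n$;
\item[(ii)] $\|E\|_1\leq4n\|E\|_\Omega$ for all $E\in\mT$;
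\item[(iii)] some matrix $Y$ supported on $\Omega$, with all lines of $\ell_1$ norm at most $\beta-1$, satisfies $\|\PT Y-UV^\top\|_\infty\leq\frac1{20n}$ and $\|\Pp Y\|\leq\frac12$.
\end{enumerate}
\end{assumption}

The algorithm receives a data matrix $D$ supported on $\Omega$ and a bound $\nu\geq\|D-M\|_\Omega$. In the noiseless case $\nu=0$. We measure progress by the convex function
\[
F(X):=\|X\|_*+\beta\|X-M\|_\Omega.
\]

We next define the subproblem. It depends on the current iterate $X$ and on an upper bound $\tau>0$ for $F(X)-F(M)$. Let $\hX=\sum_{k\leq r}\sigma_k\widehat u_k\widehat v_k^\top$ consist of the $r$ leading terms of an SVD of $X$. Let $\hA,\hB\in\reals^{n\times r}$ have columns $\sqrt{\sigma_k}\widehat u_k$ and $\sqrt{\sigma_k}\widehat v_k$, and stack them as $\hZ=(\hA;\hB)\in\reals^{2n\times r}$. Thus $\hX=\hA\hB^\top$, $\hA^\top\hA=\hB^\top\hB$ and $\|\hX\|_*=\frac12\|\hZ\|_F^2$. Set
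\begin{align}\label{eq:params}
\delta:=64s\tau,\qquad\rho:=9rs^{3/2}\delta,\qquad b_k:=\sqrt{s/n}\,\big(\sqrt{\sigma_k}+\sqrt\delta\big).
\end{align}
Obtain $\bZ$ from $\hZ$ by clipping each entry of column $k$ to $[-b_k,b_k]$, and let
\[
\mK:=\Big\{Z\in\reals^{2n\times r}:~|Z_{ik}-\bZ_{ik}|\leq2b_k\ \ \forall i,k,\quad\sum_{i,k}b_k|Z_{ik}-\bZ_{ik}|\leq\rho\Big\}.
\]
For $Z=(A;B)$, $N\in\reals^{n\times n}$ and $a\geq0$, define
\begin{align*}
H(Z,N)&:=\hX+(A-\hA)\hB^\top+\hA(B-\hB)^\top+N,\\
\Phi_a(Z,N)&:=\|\hX\|_*+\ip{\hZ}{Z-\hZ}+\|N\|_*+a\|H(Z,N)-D\|_\Omega.
\end{align*}
The map $H$ linearizes the product $AB^\top$, as in prox-linear methods \cite{CCDDDD}, and $N$ accounts for the omitted term. We call $(Z,N)$ a \emph{valid update} if $Z\in\mK$ and
\begin{align}\label{eq:valid}
\Phi_\beta(Z,N)\leq\min\{\Phi_{2\beta}(Z',N'):~Z'\in\mK,\ \|N'\|_*\leq\rho\}+\tau/4.
\end{align}
Lemma \ref{lem:solver} will show that a valid update with $N$ of low rank can be found in nearly linear time. The factor $2$ in \eqref{eq:valid} lets us use \emph{greedy matchings}, obtained by scanning the edges in order of decreasing weight. These have at least half the maximum weight.

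\begin{algorithm}[t]
\caption{Matrix completion with hard-thresholding and low-rank updates}\label{alg:main}
\begin{algorithmic}[1]
\State input: $\Omega$, $D$, parameters $r,s,\beta,\nu$
\State $w\gets$ weight of a greedy matching in $\Omega$ for the weights $|D_{ij}|$
\State $X_1\gets0$, \quad $\tau_1\gets\beta(2w+\nu)$, \quad $\gamma\gets1/(9216\,rs^{5/2})$
\For{$t=1,2,\ldots$}
\State $\hX_t\gets$ best rank-$r$ approximation of $X_t$
\State $(Z_t,N_t)\gets$ a valid update for $(X,\tau)=(X_t,\tau_t)$
\State $X_{t+1}\gets(1-\gamma)X_t+\gamma H(Z_t,N_t)$
\State $\tau_{t+1}\gets(1-\gamma/2)\tau_t+3\gamma\beta\nu$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass:main}, for every $t\geq1$ the iterates of Algorithm \ref{alg:main} satisfy $F(X_t)-F(M)\leq\tau_t$ and
\[
\frac1n\|\hX_t-M\|_1\leq24\tau_t\leq48\beta\Big(1-\frac\gamma2\Big)^{t-1}\|M\|_*+144\beta\nu.
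\]
Moreover, $\|\bZ-\hZ\|_F^2\leq\delta$ on every iteration.
\end{theorem}

\begin{remark}[the parameters]
The rate does not involve the singular values of $M$, and $r$ and $s$ need only be upper bounds. Also, $\tau_1>0$, because $0\neq M\in\mT$ and so $\|M\|_\Omega>0$ by (ii).
\end{remark}

The proof uses two lemmas. Put $W:=UV^\top+\Pp Y$ and $g(X):=\|X\|_*-\ip WX$. We have $\|W\|\leq1$ and $\ip WM=\|M\|_*$, so $g\geq0$ and $g(M)=0$.

\begin{lemma}[dimension-free growth]\label{lem:growth}
Under Assumption \ref{ass:main}, every $X$ satisfies
\[
g(X)\leq2\big(F(X)-F(M)\big),\qquad\tfrac1n\|X-M\|_1\leq20\big(F(X)-F(M)\big).
\]
\end{lemma}
\begin{proof}
Let $E=X-M$, so that $\Pp E=\Pp X$. Since $\|X\|_*\geq\ip{UV^\top}X+\|\Pp X\|_*$ and $\|\Pp Y\|\leq\frac12$, we have $\|\Pp E\|_*\leq2g(X)$. By (ii) and \eqref{eq:basic},
\begin{align}\label{eq:l1}
\tfrac1n\|E\|_1\leq4\|\PT E\|_\Omega+\|\Pp E\|_*\leq4\|E\|_\Omega+5\|\Pp E\|_*\leq4\|E\|_\Omega+10g(X).
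\end{align}
Since $W-Y=UV^\top-\PT Y$, property (iii) together with \eqref{eq:birkhoff} and \eqref{eq:l1} gives
\[
|\ip WE|\leq(\beta-1)\|E\|_\Omega+\tfrac1{20n}\|E\|_1\leq(\beta-\tfrac45)\|E\|_\Omega+\tfrac12g(X).
\]
Hence $F(X)-F(M)=g(X)+\ip WE+\beta\|E\|_\Omega\geq\frac12g(X)+\frac45\|E\|_\Omega$. Both claims follow, the second by \eqref{eq:l1}.
\end{proof}

The next lemma converts this growth into closeness between the factors of the thresholded iterate and factors of $M$.

\begin{lemma}[the thresholded center]\label{lem:center}
Suppose Assumption \ref{ass:main} holds and $F(X)-F(M)\leq\tau$. Then $\|\hX-M\|_1\leq24n\tau$. Moreover, there is $Z^*=(A^*;B^*)$ with $A^*B^{*\top}=M$ and $\frac12\|Z^*\|_F^2=\|M\|_*$ such that
\[
\textrm{(a)}\ \ \|Z^*-\hZ\|_F^2\leq\delta,\qquad\textrm{(b)}\ \ |Z^*_{ik}|\leq b_k,\qquad\textrm{(c)}\ \ \sum_{i,k}b_k|Z^*_{ik}-\hZ_{ik}|\leq\rho.
\]
\end{lemma}
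\begin{proof}
At most $r$ singular values of $W$ exceed $\frac12$. By von Neumann's trace inequality, $\ip WX\leq\|\hX\|_*+\frac12\|X-\hX\|_*$, and therefore $\|X-\hX\|_*\leq2g(X)\leq4\tau$. With Lemma \ref{lem:growth} and \eqref{eq:basic}, this proves the first claim. Also, $g(\hX)=g(X)-g(X-\hX)\leq2\tau$.

Let $\|\cdot\|_{2,1}$ denote the sum of the Euclidean norms of the rows. Expanding a matrix $E$ entry by entry and using (i) gives
\begin{align}\label{eq:incoh}
\|U^\top EV\|_*\leq\tfrac sn\|E\|_1,\qquad\|EV\|_{2,1},\ \|E^\top U\|_{2,1}\leq\sqrt{\tfrac sn}\,\|E\|_1.
\end{align}

\emph{Proof of (a) and (b).} Write $\hA=U(\hC+J)+A_\perp$ and $\hB=V(\hC-J)+B_\perp$, where $U^\top A_\perp=V^\top B_\perp=0$. Put $\theta=\|A_\perp\|_F^2+\|B_\perp\|_F^2$. Then
\[
2\tau\geq g(\hX)=2\|J\|_F^2+\tfrac12\theta-\ip{\Pp Y}{A_\perp B_\perp^\top}\geq2\|J\|_F^2+\tfrac14\theta.
\]
The symmetric part of $U^\top\hX V=(\hC+J)(\hC-J)^\top$ is $\hC\hC^\top-JJ^\top$. Hence \eqref{eq:incoh} yields
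\[
\|\hC\hC^\top-\Sigma\|_*\leq\|U^\top(\hX-M)V\|_*+\|J\|_F^2\leq25s\tau.
\]
Let $C$ minimize $\|C-\hC\|_F$ subject to $CC^\top=\Sigma$. Write $\hC=(\hC\hC^\top)^{1/2}O$ with $OO^\top=I$, so that $\Sigma^{1/2}O$ is feasible. The Powers--St{\o}rmer inequality \cite{PS} states that $\|S^{1/2}-T^{1/2}\|_F^2\leq\|S-T\|_*$ for $S,T\succeq0$. It follows that $\|C-\hC\|_F^2\leq25s\tau$.

Set $A^*=UC$ and $B^*=VC$. These satisfy the two stated identities, and
\[
\|Z^*-\hZ\|_F^2=2\|C-\hC\|_F^2+2\|J\|_F^2+\theta\leq50s\tau+8\tau\leq\delta.
\]
Moreover $\|Ce_k\|_2=\|A^*e_k\|_2\leq\sqrt{\sigma_k}+\sqrt\delta$, which with (i) gives (b).

\emph{Proof of (c).} Let $L=A^*-\hA$, $R=B^*-\hB$, and
\[
\Theta:=LB^{*\top}+A^*R^\top=M-\hX+LR^\top.
\]
By \eqref{eq:basic} and (a), $\|\Theta\|_1\leq n(24\tau+\delta/2)\leq n\delta$. We must rule out cancellation between the two terms defining $\Theta$.

The matrix $C$ is optimal among its right rotations, so $C^\top\hC$ is symmetric. Hence so is $A^{*\top}L+B^{*\top}R=2C^\top(C-\hC)$. This is the first identity below. The second follows from $\hA^\top\hA=\hB^\top\hB$ and $A^{*\top}A^*=B^{*\top}B^*$:
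\begin{align*}
A^{*\top}L-L^\top A^*+B^{*\top}R-R^\top B^*&=0,\\
A^{*\top}L+L^\top A^*-B^{*\top}R-R^\top B^*&=L^\top L-R^\top R.
\end{align*}
Put $P=U^\top L$ and $Q=V^\top R$. Adding the identities gives $\|C^\top P-Q^\top C\|_F\leq\delta/2$. Since $\ip xy\geq-\frac14\|x-y\|^2$ in any inner product space,
\[
\ip{PC^\top}{CQ^\top}=\ip{C^\top P}{Q^\top C}\geq-\delta^2/16.
\]
On the other hand, $PC^\top+CQ^\top=U^\top\Theta V$ has Frobenius norm at most $s\delta$ by \eqref{eq:incoh}. Therefore $\|PC^\top\|_F^2+\|CQ^\top\|_F^2\leq s^2\delta^2+\delta^2/8\leq(2s\delta)^2$.

Now $\Theta V=LC^\top+UCQ^\top$, so \eqref{eq:incoh} and the Cauchy--Schwarz inequality give
\[
\|LC^\top\|_{2,1}\leq\sqrt{sn}\,\delta+\sqrt n\,\|CQ^\top\|_F\leq3\sqrt n\,s\delta.
\]
Since $\sqrt{\sigma_k}Le_k=L\hB^\top\widehat v_k=LC^\top V^\top\widehat v_k-LR^\top\widehat v_k$, we get $\sqrt{\sigma_k}\|Le_k\|_1\leq\sqrt n(3s+\frac12)\delta$. By (a), also $\sqrt\delta\|Le_k\|_1\leq\sqrt n\,\delta$. Thus $b_k\|Le_k\|_1\leq\frac92s^{3/2}\delta$. The same argument applied to $\Theta^\top U=RC^\top+VCP^\top$ gives the same bound for $R$. Summing over $k$ proves (c).
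\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove $F(X_t)-F(M)\leq\tau_t$ by induction. For $t=1$ it follows from $F(0)=\beta\|M\|_\Omega\leq\beta(2w+\nu)$. Suppose it holds on iteration $t$, and drop the index $t$.

Let $Z^*$ be given by Lemma \ref{lem:center}. By (b), $Z^*$ lies in the box onto which $\hZ$ is clipped. Hence both $|\bZ_{ik}-Z^*_{ik}|$ and $|\bZ_{ik}-\hZ_{ik}|$ are at most $|Z^*_{ik}-\hZ_{ik}|$. It follows that $Z^*\in\mK$ and $\|\bZ-\hZ\|_F^2\leq\delta$.

For $N^*=(A^*-\hA)(B^*-\hB)^\top$ we have $H(Z^*,N^*)=M$ and $\|N^*\|_*\leq\frac12\|Z^*-\hZ\|_F^2\leq\rho$. Consequently $\Phi_{2\beta}(Z^*,N^*)\leq\frac12\|Z^*\|_F^2+2\beta\nu$, and the valid update $(Z,N)$ satisfies
\begin{align}\label{eq:value}
\Phi_\beta(Z,N)\leq F(M)+2\beta\nu+\tau/4.
\end{align}
The two constraints defining $\mK$ imply $\|Z-\bZ\|_F^2\leq2\rho$. Since $\delta\leq\rho/9$, this gives $\|Z-\hZ\|_F^2\leq4\rho$.

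Write $Z-\hZ=(L;R)$. The next iterate can be expressed as
\[
X_{t+1}=(1-\gamma)(X-\hX)+(\hA+\gamma L)(\hB+\gamma R)^\top-\gamma^2LR^\top+\gamma N.
\]
Apply \eqref{eq:basic} to the two products and use $\|X-\hX\|_*=\|X\|_*-\|\hX\|_*$. This gives
\[
\|X_{t+1}\|_*\leq(1-\gamma)\|X\|_*+\gamma\big(\|\hX\|_*+\ip{\hZ}{Z-\hZ}+\|N\|_*\big)+\gamma^2\|Z-\hZ\|_F^2.
\]
By convexity, $\|X_{t+1}-M\|_\Omega\leq(1-\gamma)\|X-M\|_\Omega+\gamma(\|H(Z,N)-D\|_\Omega+\nu)$. Therefore
\[
F(X_{t+1})\leq(1-\gamma)F(X)+\gamma\big(\Phi_\beta(Z,N)+\beta\nu\big)+4\gamma^2\rho.
\]
By \eqref{eq:params}, $\gamma=\tau/(16\rho)$. Substituting \eqref{eq:value}, we obtain
\[
F(X_{t+1})-F(M)\leq(1-\gamma)\tau+\gamma\tau/2+3\gamma\beta\nu=\tau_{t+1},
\]
which completes the induction.

Finally, $\tau_t-6\beta\nu=(1-\gamma/2)^{t-1}(\tau_1-6\beta\nu)$ and $\tau_1\leq\beta(2\|M\|_*+3\nu)$. The bound on $\hX_t$ now follows from Lemma \ref{lem:center}.
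\end{proof}

\section{Applications}\label{sec:apps}
We first verify Assumption \ref{ass:main} for random samples, and then bound the total running time.

\subsection{Sampling at the optimal rate}

\begin{theorem}\label{thm:sampling}
There is an absolute constant $C_0$ with the following property. Suppose $n\geq3$, Assumption \ref{ass:main}(i) holds, and $\Omega_0\sim\mathrm{Ber}(p)$ with $C_0s\log n/n\leq p\leq1$. With probability at least $1-n^{-5}$, every $\Omega\supseteq\Omega_0$ satisfies Assumption \ref{ass:main} with $\beta=501s$.
\end{theorem}

Property (ii) follows from the contraction argument for $\ell_1$ subspace embeddings \cite{Talagrand,CP}. For (iii) we start from the golfing scheme of Gross \cite{Gross}, and track the entries and the line norms of the residual as Chen does \cite{Chen}. That analysis halves the residual in each round and pays a factor $\log n$ in the sampling rate \emph{in every round}, so that no entry or line is ever unlucky. We instead give each entry a number of samples proportional to the current residual near it, in the spirit of magnitude-based sparsification \cite{AM}. An unlucky line then draws extra samples only while it needs them, and the factor $\log n$ is paid once in total.

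We use three published inequalities.
\begin{itemize}
\item \emph{Contraction} \cite[Theorem 4.12]{LT}. For independent random signs $\varepsilon_e$, a bounded set $S$ of vectors and $a\geq1$, the $L_a$ norm of $\sup_{x\in S}|\sum_e\varepsilon_e|x_e||$ is at most twice that of $\sup_{x\in S}|\sum_e\varepsilon_ex_e|$.
\item \emph{Matrix Bernstein} \cite{Tropp}. Let $\xi_l$ be independent mean-zero $n\times n$ matrices with $\|\xi_l\|\leq a$ and $\|\sum\Ex\xi_l\xi_l^\top\|,\|\sum\Ex\xi_l^\top\xi_l\|\leq v$. Then $\|\sum\xi_l\|\leq c(\sqrt{v\log n}+a\log n)$ with probability at least $1-n^{-12}$, for an absolute constant $c$.
\item \emph{Pinelis--Sakhanenko} \cite{PiSa}. Independent mean-zero vectors $\xi_l$ in a Euclidean space satisfy $\Ex\cosh\|\sum\xi_l\|_2\leq\prod\Ex(e^{\|\xi_l\|_2}-\|\xi_l\|_2)$.
\end{itemize}
Let $\omega(x):=\min\{x,x^2\}$ for $x\geq0$. We have $e^{\omega(x)/3}\leq\cosh x$, and $e^x-x\leq1+x^2$ on $[0,1]$. So when all $\|\xi_l\|_2\leq1$, the last inequality gives
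\begin{align}\label{eq:mgf}
\Ex\exp\Big(\tfrac13\,\omega\big(\|\textstyle\sum_l\xi_l\|_2\big)\Big)\leq\exp\Big(\sum_l\Ex\|\xi_l\|_2^2\Big).
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:sampling}]
It suffices to treat $\Omega=\Omega_0$. Write $\lambda=s/n$ and $\ell=\log n$. Identify an entry $e=(i,j)$ with the matrix $e_ie_j^\top$, and put $\PT(f,e)=\ip f{\PT e}$. Since $\|\PT e\|_F^2\leq2\lambda$,
\begin{align}\label{eq:kernel}
|\PT(f,e)|\leq2\lambda,\qquad\sum_e\PT(f,e)^2\leq2\lambda.
\end{align}

\emph{Step 1: property (ii).} Let $\chi_e$ be the indicator of $e\in\Omega_0$, and define
\[
\Gamma:=\sup_{E\in\mT,\,\|E\|_1\leq1}\Big|\sum_e(\chi_e/p-1)|E_e|\Big|.
\]
Take $a=10\ell$. By symmetrization, contraction, and the identity $E=\PT E$,
\[
\|\Gamma\|_{L_a}\leq4\,\Big\|\max_f\Big|\sum_e\varepsilon_e\frac{\chi_e}p\PT(f,e)\Big|\,\Big\|_{L_a}.
\]
By \eqref{eq:kernel}, each inner sum has variance at most $2\lambda/p$ and terms bounded by $2\lambda/p$. The scalar Bernstein inequality bounds its $L_a$ norm by $O(\sqrt{a\lambda/p}+a\lambda/p)$. The maximum over $f$ costs a factor $n^{2/a}=O(1)$. So for large $C_0$ we have $\|\Gamma\|_{L_a}\leq\frac16$, and Markov's inequality gives $\Pr[\Gamma>\frac12]\leq n^{-10}$.

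By Chernoff's bound, except with probability $n^{-10}$, every line contains at most $2np$ entries of $\Omega_0$. On these two events, \eqref{eq:birkhoff} gives, for all $E\in\mT$,
\[
\|E\|_1\leq\frac2p\sum_{e\in\Omega_0}|E_e|\leq4n\|E\|_{\Omega_0}.
\]

\emph{Step 2: construction of $Y$.} Let $q=C\lambda$, where $C\geq48$ is an absolute constant fixed in Step 4, and let $m_{\max}=\lfloor250\ell\rfloor$. Give each entry an infinite sequence of independent coins with success probability $q$. Take $C_0\geq250C$, so that $m_{\max}q\leq p$. We can then couple the coins with $\Omega_0$ so that $\Omega_0$ contains every entry having a success among its first $m_{\max}$ coins.

A \emph{feature} is one of the following $n^2+2n$ functions of a matrix $E$:
\[
\phi_e(E)=|E_e|,\qquad\phi_{i\cdot}(E)=\sqrt\lambda\,\|E_{i\cdot}\|_2,\qquad\phi_{\cdot j}(E)=\sqrt\lambda\,\|E_{\cdot j}\|_2.
\]
Put $h_k=2^{1-k}\lambda/\ell$ and $E^1=UV^\top/h_1$. By (i), every feature of $E^1$ is at most $\ell$.

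We run $k_0=\lceil\log_2(1480s)\rceil\leq13\ell$ rounds. In round $k$, entry $e=(i,j)$ reads its next
\[
m^k_e:=\big\lceil\max\{1,\ \phi_e(E^k),\ \phi_{i\cdot}(E^k),\ \phi_{\cdot j}(E^k)\}\big\rceil
\]
coins $\chi^k_{e,l}\in\{0,1\}$. Define
\[
\Xi^k_e:=\frac{E^k_e}{m^k_e}\sum_{l=1}^{m_e^k}\Big(\frac{\chi^k_{e,l}}q-1\Big),\qquad E^{k+1}:=-2\PT\Xi^k,\qquad Y:=\sum_{k=1}^{k_0}h_k(E^k+\Xi^k).
\]
The matrix $Y$ vanishes at every entry that has read no successful coin. Since all $E^k$ lie in $\mT$,
\begin{align}\label{eq:telescope}
\PT Y=UV^\top-h_{k_0+1}E^{k_0+1},\qquad\Pp Y=\sum_{k=1}^{k_0}h_k\Pp\Xi^k.
\end{align}
Conditionally on the earlier rounds, $\Xi^k$ is a sum of independent mean-zero terms, each supported on a single entry and of magnitude at most $1/q$. The conditional variance $v_e$ of $\Xi^k_e$ is at most $(E^k_e)^2/(m^k_eq)$. By the choice of $m^k_e$,
\begin{align}\label{eq:var}
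v_e\leq\frac{\omega(\phi_e(E^k))}q,\qquad\sum_jv_{ij}\leq\frac{\omega(\phi_{i\cdot}(E^k))}{\lambda q},\qquad\sum_iv_{ij}\leq\frac{\omega(\phi_{\cdot j}(E^k))}{\lambda q}.
\end{align}

\emph{Step 3: the total size of each feature.} We claim that there are nonrandom weights $\pi_{\phi\psi}\geq0$, indexed by features and satisfying $\sum_\psi\pi_{\phi\psi}\leq1$, such that
\begin{align}\label{eq:drift}
\Ex\Big[e^{\omega(\phi(E^{k+1}))/3}\,\Big|\,\textrm{rounds before }k\Big]\leq\exp\Big(\frac8C\sum_\psi\pi_{\phi\psi}\,\omega(\psi(E^k))\Big).
\end{align}
Each $\phi(E^{k+1})$ is the Euclidean norm of a linear image of $\Xi^k$. By \eqref{eq:mgf}, it is enough to bound the summands and their total variance.

For $\phi=\phi_f$, \eqref{eq:kernel} bounds the summands by $4\lambda/q\leq1$. The total variance is $4\sum_e\PT(f,e)^2v_e$. By \eqref{eq:var}, the claim holds with weight $\PT(f,e)^2/(2\lambda)$ on $\phi_e$.

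For $\phi=\phi_{i\cdot}$, note that row $i$ of $\PT(e_{i'}e_j^\top)$ equals
\[
\mathbf 1_{i'=i}\,e_j^\top VV^\top+(UU^\top)_{ii'}\,e_j^\top(I-VV^\top).
\]
The two terms are orthogonal, so the squared norm of this row is at most $y_{i'}:=\lambda\mathbf 1_{i'=i}+(UU^\top)_{ii'}^2$. These numbers satisfy $\sum_{i'}y_{i'}\leq2\lambda$. The summands are thus bounded by $2\sqrt2\lambda/q\leq1$, and the total variance is at most $4\lambda\sum_{i'}y_{i'}\sum_jv_{i'j}$. By \eqref{eq:var}, the claim holds with weight $y_{i'}/(2\lambda)$ on $\phi_{i'\cdot}$. Columns are symmetric, which proves \eqref{eq:drift}.

Now define
\[
\Lambda:=\max_\phi\sum_{k=1}^{k_0+1}\omega(\phi(E^k)).
\]
Iterating \eqref{eq:drift} shows that, for each $\phi$,
\[
\Ex\exp\Big(\sum_{k=1}^{k_0}\Big[\frac13\omega(\phi(E^{k+1}))-\frac8C\sum_\psi\pi_{\phi\psi}\,\omega(\psi(E^k))\Big]\Big)\leq1.
\]
By Markov's inequality and a union bound, except with probability $n^{-9}$, the exponent is at most $12\ell$ for all features. On this event $\Lambda\leq\ell+36\ell+24\Lambda/C$, and so
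\begin{align}\label{eq:Lambda}
\Lambda\leq74\ell.
\end{align}

\emph{Step 4: property (iii).} The number $m^k_e$ is at most $1$ plus the sum of $\omega$ over the three features in its definition. By \eqref{eq:Lambda}, each entry therefore reads at most $k_0+3\Lambda\leq m_{\max}$ coins in total. Hence $Y$ is supported on $\Omega_0$.

Except with probability $n^{-10}$, in every line the first $m_{\max}$ coins of the $n$ entries contain at most $2nm_{\max}q$ successes altogether. Each success contributes at most $h_1/q$ in absolute value to $Y$. So every line of $Y$ has $\ell_1$ norm at most $2nm_{\max}h_1\leq500s$.

By \eqref{eq:telescope} and \eqref{eq:Lambda}, $\|\PT Y-UV^\top\|_\infty\leq74\ell\,h_{k_0+1}=74\lambda2^{-k_0}\leq\frac1{20n}$.

Finally, apply matrix Bernstein conditionally in each round, with $a=1/q$ and, by \eqref{eq:var}, $v=\max_\phi\omega(\phi(E^k))/(\lambda q)$. All $k_0$ bounds hold except with probability $n^{-9}$. Together with \eqref{eq:Lambda} they give
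\[
\|\Pp Y\|\leq\sum_kh_k\,c\Big(\sqrt{\frac{74\ell^2}{\lambda q}}+\frac\ell q\Big)\leq2c\Big(\sqrt{\frac{74}C}+\frac1C\Big).
\]
We fix $C$ so that this is at most $\frac12$. The failure probabilities sum to at most $5n^{-9}\leq n^{-5}$.
\end{proof}

\begin{corollary}[nuclear norm minimization]\label{cor:nnm}
Let $M$ be $\mu$-incoherent of rank at most $r$, and let $\Omega_0\sim\mathrm{Ber}(p)$ with $n\geq3$ and $C_0\mu r\log n/n\leq p\leq1$. With probability at least $1-n^{-5}$, $M$ is the unique solution of \eqref{eq:nnm} for every $\Omega\supseteq\Omega_0$.
\end{corollary}
\begin{proof}
A feasible $X$ has $F(X)=\|X\|_*$. By Theorem \ref{thm:sampling} with $s=\mu r$ and Lemma \ref{lem:growth}, $\|X\|_*\geq\|M\|_*+\|X-M\|_1/(20n)$.
\end{proof}

\subsection{Semi-random completion in nearly linear time}
We count real arithmetic operations. Elementary functions and Gaussian samples have unit cost, and the SVD of a $k\times k$ matrix costs $O(k^3)$. Low-rank matrices are stored in factored form. The following lemma is proved in Appendix \ref{app:solver}.

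\begin{lemma}\label{lem:solver}
Suppose $\|\bZ-\hZ\|_F^2\leq\delta$, and let $\zeta\in(0,\frac12)$. There is a randomized algorithm that returns a valid update $(Z,N)$ with probability at least $1-\zeta$. The rank of $N$ is at most $\poly(r,s,\beta,\log(n/\zeta))$, and the running time is $(|\Omega|+n)\poly(r,s,\beta,\log(n/\zeta))$.
\end{lemma}

\begin{corollary}[semi-random matrix completion]\label{cor:main}
Under the hypotheses of Corollary \ref{cor:nnm}, the following holds with probability at least $1-n^{-5}$ over $\Omega_0$. Let $\Omega\supseteq\Omega_0$, $\epsilon\in(0,1)$ and $\sigma\geq0$ be arbitrary, and let $D$ be any data with $|D_{ij}-M_{ij}|\leq\sigma$ on $\Omega$. Given $\Omega,D,\mu,r,\sigma,\epsilon$, Algorithm \ref{alg:main} returns a matrix $\hX$ of rank at most $r$ in time
\[
(|\Omega|+n)\poly(\mu,r,\log(n/\epsilon)).
\]
With probability at least $1-n^{-5}$ over the algorithm's randomness,
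\[
\|\hX-M\|_1\leq\epsilon\|M\|_F+O(\mu r\,n^2\sigma).
\]
In particular, if $\sigma=0$ then $\|\hX-M\|_F\leq\epsilon\|M\|_F$.
\end{corollary}
\begin{proof}
Take $s=\mu r$, $\beta=501s$ and $\nu=n\sigma$. Since $\|M\|_*\leq\sqrt r\|M\|_F$ and $s\leq n$, Theorems \ref{thm:main} and \ref{thm:sampling} give the error bound for $\hX_T$ with $T=O(rs^{5/2}\log(n/\epsilon))$.

Compute the updates by Lemma \ref{lem:solver} with $\zeta=n^{-5}/T$. By Theorem \ref{thm:main}, its hypothesis holds as long as the earlier updates were valid. Each update has rank at most $2r+\operatorname{rank}(N_t)$, so every iterate has a factorization of width $k=\poly(\mu,r,\log(n/\epsilon))$. Hard-thresholding such an iterate takes two QR decompositions and one $k\times k$ SVD, that is, $O(nk^2+k^3)$ operations.
\end{proof}

The corollary covers the sampling model of \cite{KLLST24}, since a set sampled independently with probabilities $p_{ij}\geq p$ can be coupled to contain a $\mathrm{Ber}(p)$ set.

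\section{On the Dependence on the Rank}\label{sec:limits}
The sampling rate in Corollary \ref{cor:main} is optimal up to a constant factor, but the dependence of the running time on $\mu r$ is surely not. The polynomial has large degree, and we have not tried to reduce it. The bound is nearly linear when $\mu r$ is polylogarithmic in $n$, and almost linear when $\mu r=n^{o(1)}$. We make no claim of practical efficiency, nor of optimality of the factor $\mu r$ in the noise term. Checking a rank-$r$ solution against the data takes $O(|\Omega|r)$ time, and we leave open whether semi-random completion is possible within logarithmic factors of that.

\appendix
\section{Proof of Lemma \ref{lem:solver}}\label{app:solver}
We run two online learners against greedy matchings. The learner for $Z$ uses exponential weights with caps, as in \cite{WK}. The learner for $N$ uses matrix exponential weights with a random sketch, as in \cite{AK}.

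Both rely on the following regret bound \cite[Theorem 2.11]{SS}. Let $\psi$ be $1$-strongly convex with respect to some norm on a compact convex set, with $\max\psi-\min\psi\leq\ell$. Let $f_1,\ldots,f_K$ be linear and $G$-Lipschitz in that norm. If $x_k$ minimizes $\psi+\eta\sum_{l<k}f_l$, where $\eta=\sqrt{\ell/K}/G$, then every $x$ in the set satisfies
\begin{align}\label{eq:ftrl}
\frac1K\sum_{k=1}^K\big(f_k(x_k)-f_k(x)\big)\leq2G\sqrt{\ell/K}.
\end{align}
In this proof we set
\[
\ell=\log(4nr+1),\qquad K=\big\lceil(128\beta\rho/\tau)^2\ell\big\rceil,\qquad\epsilon_0=\tau/(24\beta\rho).
\]
Recall that $\rho/\tau=576rs^{5/2}$.

\emph{The two domains.} Let $z$ range over probability vectors with coordinates $z_0$ and $z^\pm_{ij}$, for $i\leq2n$ and $j\leq r$, subject to $z\leq c$. The caps are $c_0=1$ and $c^\pm_{ij}=2b_j^2/\rho$. The affine map
\[
Z(z)_{ij}:=\bZ_{ij}+\rho(z^+_{ij}-z^-_{ij})/b_j
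\]
sends this set onto $\mK$.

Let $P$ range over positive semidefinite matrices of trace one with diagonal blocks of sizes $n,n,1$. Define
\[
N(P):=2\rho P_{12},\qquad d(P):=\rho(\trace P_{11}+\trace P_{22}).
\]
By \eqref{eq:basic}, $\|N(P)\|_*\leq d(P)$. Conversely, if $\|N'\|_*\leq\rho$, let $Q$ stack the balanced SVD factors of $N'$. Then $P'=\frac1{2\rho}QQ^\top\oplus(1-\|N'\|_*/\rho)$ satisfies $N(P')=N'$ and $d(P')=\|N'\|_*$.

\emph{The losses.} In step $k$ the learners propose $z_k$ and $P_k$. We compute a low-rank approximation $\widetilde P_k$ of $P_k$, described below, which lies in the same domain. We find a greedy matching in $\Omega$ for the absolute values of the residual $H(Z(z_k),N(\widetilde P_k))-D$. Let $G_k$ hold the signs of the residual on this matching, and zeros elsewhere. Define the affine function
\[
f_k(z,P):=\|\hX\|_*+\ip{\hZ}{Z(z)-\hZ}+d(P)+2\beta\ip{G_k}{H(Z(z),N(P))-D}.
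\]
Let $(z',P')$ represent a minimizer $(Z',N')$ in \eqref{eq:valid}. Then
\begin{align}\label{eq:sandwich}
\Phi_\beta(Z(z_k),N(\widetilde P_k))\leq f_k(z_k,\widetilde P_k),\qquad f_k(z',P')\leq\Phi_{2\beta}(Z',N').
\end{align}
Up to an additive constant,
\[
f_k(z,P)=\ip{S_k\hZ}{Z(z)}+\rho\ip{S_k\oplus0}P,\qquad S_k:=\begin{pmatrix}I&2\beta G_k\\2\beta G_k^\top&I\end{pmatrix}.
\]
Every row of the symmetric matrix $S_k$ has $\ell_1$ norm at most $3\beta$, and so $\|S_k\|\leq3\beta$.

\emph{Regret for $z$.} Use the negative entropy, whose Hessian form is $y\mapsto\sum_ay_a^2/z_a$. This form is at least $\|y\|_1^2$ by Cauchy--Schwarz. Because of the caps, it is also at least $\|y\|_c^2:=\sum_ay_a^2/c_a$. So the regularizer is $1$-strongly convex for the norm $\max\{\|y\|_1,\|y\|_c\}$.

If $z$ changes by $y$, then $Z(z)$ changes by a matrix $\Delta$ with $\sum_{i,j}b_j|\Delta_{ij}|\leq\rho\|y\|_1$ and $\|\Delta\|_F\leq2\sqrt\rho\|y\|_c$. Split $\hZ=\bZ+(\hZ-\bZ)$. The entries in column $j$ of $S_k\bZ$ are at most $3\beta b_j$ in magnitude, and $\|S_k(\hZ-\bZ)\|_F\leq3\beta\sqrt\delta\leq\beta\sqrt\rho$. Hence
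\[
|\ip{S_k\hZ}\Delta|\leq3\beta\rho\|y\|_1+2\beta\rho\|y\|_c,
\]
and \eqref{eq:ftrl} applies with $G=5\beta\rho$. The iterate has coordinates $\min\{c_a,\theta e^{-\eta u_a}\}$, where $u$ is the cumulative gradient. The normalizer $\theta$ is found by sorting the breakpoints.

\emph{Regret for $P$.} The negative von Neumann entropy is $1$-strongly convex for the nuclear norm, by the quantum Pinsker inequality. So \eqref{eq:ftrl} applies with $G=3\beta\rho$. The iterate is
\[
P_k=\frac{e^{2T_k}}{\trace e^{2T_k}},\qquad T_k=-\frac{\eta\rho}2\sum_{l<k}S_l\oplus0.
\]
The matrix $T_k$ has $O(nK)$ nonzero entries and $\|T_k\|\leq\sqrt{K\ell}$.

\emph{The sketch.} We never form $P_k$. Let $\epsilon_1$ be a sufficiently small constant multiple of $\epsilon_0$. A Taylor polynomial $J$ of $e^{T_k}$, of degree $O(\sqrt{K\ell}+\log(1/\epsilon_1))$, satisfies $\|J-e^{T_k}\|\leq\epsilon_1e^{-\|T_k\|}$. Every row of $e^{T_k}$ has norm at least $e^{-\|T_k\|}$, so $J$ approximates each row to relative error $\epsilon_1$.

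Let $\Gamma$ have $m=O(\epsilon_1^{-2}\log(nK/\zeta))$ columns and fresh independent Gaussian entries of mean zero and variance $1/m$. By the Johnson--Lindenstrauss lemma, except with probability $\zeta/K$, multiplication by $\Gamma$ preserves the inner product of any two rows of $J$ up to $\epsilon_1$ times the product of their norms. On this event, $\widetilde P_k:=J\Gamma\Gamma^\top J/\|J\Gamma\|_F^2$ satisfies
\[
|(\widetilde P_k-P_k)_{ab}|\leq\epsilon_0\sqrt{(P_k)_{aa}(P_k)_{bb}}\leq\tfrac{\epsilon_0}2\big((P_k)_{aa}+(P_k)_{bb}\big)\qquad\textrm{for all }a,b.
\]
By the bound on the rows of $S_k$, it follows that
\begin{align}\label{eq:sketch}
|f_k(z_k,\widetilde P_k)-f_k(z_k,P_k)|\leq3\beta\rho\epsilon_0=\tau/8.
\end{align}
This holds for all signed matchings at once, so it does not matter that $G_k$ depends on the sketch.

\emph{The output.} Return the averages $Z=\frac1K\sum_kZ(z_k)\in\mK$ and $N=\frac1K\sum_kN(\widetilde P_k)$. Convexity of $\Phi_\beta$, together with \eqref{eq:sandwich}, \eqref{eq:sketch} and the two regret bounds, gives
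\[
\Phi_\beta(Z,N)\leq\Phi_{2\beta}(Z',N')+16\beta\rho\sqrt{\ell/K}+\tau/8\leq\Phi_{2\beta}(Z',N')+\tau/4.
\]
So the update is valid, and $\operatorname{rank}(N)\leq Km$.

Each step computes $J\Gamma$ by sparse matrix products, evaluates the residual on $\Omega$ in $O(|\Omega|(r+m))$ operations, and sorts $|\Omega|$ edges and $O(nr)$ breakpoints. Since $K$, $m$ and the Taylor degree are polynomial in $r$, $s$, $\beta$ and $\log(n/\zeta)$, the running time is as claimed.\qed

\end{document}
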